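# Sub-power-law bounds on wave packet spreading in disordered ladders with synthetic gauge fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider wave packets in a disordered nonlinear Schrödinger ladder threaded by a synthetic magnetic flux. Simulations of this model show homogeneous subdiffusion, $m_2\simeq g\tau^{1/3}$, with a flux-dependent prefactor. We prove that such spreading cannot continue indefinitely, at any flux, disorder strength or nonlinearity. Almost surely the peak density eventually stays above $1/R(\tau)$, where $R(\tau)=\exp(K\sqrt{\ln\tau\,\ln\ln\tau})$. Moreover, $\sqrt{m_2}$ exceeds the range of the sites that have reached a comparable density by at most $R(\tau)$. The previous bound on the peak has $(\ln\tau)^{3/4}$ in the exponent and concerns chains without linear hopping. Our proof works at fixed hopping and does not use time-reversal symmetry. It rests on rare regions where two periodic potentials with disjoint spectra meet.

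## I. Introduction

Interactions couple the localized modes of a disordered condensate and allow a wave packet to spread. In one dimension, simulations give a power law for the second moment, $m_2\simeq g\tau^{\alpha}$ with $\alpha\simeq1/3$ [1]. Yu and Flach [2] found the same exponent in a ladder whose time-reversal symmetry is broken by a flux, with a prefactor that depends non-monotonically on the flux. Their theory describes a homogeneous packet whose density falls as $\tau^{-1/6}$. Whether such laws are asymptotic is disputed. Basko's theory of weak chaos predicts spreading slower than any power [3].

Rigorous bounds for general initial states have mostly been obtained near the atomic limit.

- For small hopping and nonlinearity, both of size $\varepsilon$, localization persists for all polynomial times [4], and up to times $\exp(c\ln^2\varepsilon/\ln|\ln\varepsilon|)$ [5,6]. Reference [6] bounds $m_2$ itself and poses the case of fixed hopping as an open problem.
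- A small power-law bound on $m_2$ holds for a weak, spatially decaying nonlinearity [7]. The preprint [8] announces such a bound without the decay, again for small couplings.
- The closest result to ours is by De Roeck, Giacomin, Hannani and Huveneers [9]. For chains with quartic coupling and no linear hopping, they prove that the peak eventually exceeds $\exp[-2(\ln\tau)^{3/4}]$.

At fixed hopping, special localized solutions have been constructed [10], and thermal transport in the Klein-Gordon chain is known to be slower than any power of the nonlinearity [11]. The obstacle is the control of small denominators $\sum_\mu k_\mu E_\mu$, because the eigenvalues $E_\mu$ are correlated. The estimate of Ref. [11] relies on structure that the Schrödinger equation lacks.

In this work we treat the ladder of Ref. [2] with no smallness assumption, and we lower the exponent $3/4$ to $1/2$, up to a double logarithm. We take the idea of normal-form barriers from Refs. [4,7], and the trapping of the peak between barriers from Ref. [9]. The new ingredient is the construction of the barriers. We locate rare regions in which every mode belongs to one side. Shifting the potential on that side then moves every denominator that transfers norm across the region, with a slope bounded below. The other denominators need no estimate.

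## II. Model

Sites are $x=(\nu,l)$, with leg $\nu=1,2$ and rung $l\in\mathbb Z$. With $\Psi_l=(\psi_{1,l},\psi_{2,l})^T$, the dynamics is

$$i\dot\psi_x=(H\psi)_x+\beta|\psi_x|^2\psi_x,\qquad (H\psi)_l=D_l\Psi_l-J\Psi_{l+1}-J^{-1}\Psi_{l-1},\tag{1}$$

$$J=\begin{pmatrix}e^{-2\pi iq}&0\\0&1\end{pmatrix},\qquad D_l=\begin{pmatrix}\epsilon_{1,l}&-1\\-1&\epsilon_{2,l}\end{pmatrix}.$$

The $\epsilon_x$ are independent and uniform on $[-W/2,W/2]$. The flux $q$, the disorder $W>0$ and the real nonlinearity $\beta$ are arbitrary. The initial state has norm one and is supported in $|l|\le l_0$. We write

$$n_l=\|\Psi_l\|^2,\qquad n_{\max}=\max_l n_l,\qquad m_2=\sum_l l^2n_l,\qquad P=\Big(\sum_l n_l^2\Big)^{-1}.$$

The total norm is conserved, and the current from $l$ to $l+1$ is at most $n_l+n_{l+1}$ in modulus. Hence $M=\sum_l(1+|l|)^4n_l$ obeys $\dot M\le CM^{3/4}$, which gives the ballistic bound

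$$\sum_l l^4n_l(\tau)\le C(l_0)\,(1+\tau)^4.\tag{2}$$

Unless indicated otherwise, $C$ and $c$ denote positive constants depending only on $W$ and $q$.

## III. Linear equation properties

### A. Clean system

The Bloch matrix of the clean ladder is

$$h(k)=-\begin{pmatrix}2\cos(k-2\pi q)&1\\1&2\cos k\end{pmatrix}.$$

Its two bands are analytic and never touch, and its eigenvectors are nonzero on both legs. For each $E$, $\det[h(k)-E]$ is a trigonometric polynomial of degree two. Apart from finitely many energies, it therefore has $0$, $2$ or $4$ real roots modulo $2\pi$, all simple.

**Lemma 1.** For every real $E$ and every open interval $I$, some periodic potential with values in $I$ has $E$ outside its spectrum.

*Proof.* Start from a constant potential in $I$ for which the roots are simple. If there are no roots, we are done.

Suppose there are two roots $k_1,k_2$. They lie on one band and have velocities $v_1v_2<0$. Thus $k_1-k_2$ is strictly monotone in the energy, and a small change of the constant makes it a rational multiple of $2\pi$. Add $\lambda\cos[(k_1-k_2)l]$ on leg 1. In the reduced Brillouin zone the two states cross at a single point. At distance $p$ from that point, the Schur complement onto them is

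$$\begin{pmatrix}v_1p&\lambda u\\ \lambda\bar u&v_2p\end{pmatrix}+O(p^2+\lambda^2).$$

Here $u\ne0$, since both eigenvectors are nonzero on leg 1. The leading determinant $v_1v_2p^2-\lambda^2|u|^2$ is negative definite, so a small $\lambda\neq0$ opens a gap at $E$.

Suppose there are four roots. When $v$ is added to both sites of a rung, its transfer matrix is

$$T(v)=U(v)T(0),\qquad U(v)=\begin{pmatrix}1&vJ^{-1}\\0&1\end{pmatrix}.$$

The matrix $T(0)$ has four distinct unimodular eigenvalues, so $T(0)^{-1}$ is a limit of its positive powers. The closure of the semigroup generated by the $T(v)$ with small $v$ therefore contains $U(v)$, and also $U(v)^jT(0)=T(jv)$ for all $j\geq1$. For large $j$, $T(jv)$ has no unimodular eigenvalue. The same holds for a nearby finite product, whose periodic repetition is the required potential. ∎

### B. Disorder

Let $H_\Lambda$ be the restriction of $H$ to a finite interval of rungs $\Lambda$, with modes $\Phi_\mu$ and levels $E_\mu$. Let $G_\Lambda(l,l')$ be the $2\times2$ blocks of $(H_\Lambda-E)^{-1}$. We use four standard facts, all valid for complex hopping.

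1. *Combes-Thomas bound* [12]. At distance at least $\kappa$ from the spectrum, $\|G(l,l')\|\le C_\kappa e^{-c_\kappa|l-l'|}$.
2. *A priori bound* [12,13]. The average of $\|G_\Lambda(l,l')\|^{1/2}$ over the potentials on rungs $l$ and $l'$ is at most a constant $C_0$, uniformly in everything else.
3. *Eigenfunction correlators* [12,13]. If $\mathbb E\|G_\Lambda(l,l')\|^{1/2}$ decays exponentially, uniformly in $\Lambda$ and in $E$ on an interval containing the spectrum, then so does $\mathbb E\sum_\mu\|\Phi_{\mu,l}\|\|\Phi_{\mu,l'}\|$.
4. *Minami estimate* [14]. Let $m$ sites carry independent potentials with densities at most $p_*$. The probability of two or more levels in a given interval of length $s$ is at most $C(p_*ms)^2$.

**Lemma 2.** For all $W>0$ and $q$, $\mathbb E\|G_\Lambda(l,l')\|^{1/2}\le Ce^{-c|l-l'|}$, uniformly in $\Lambda$ and in $E$ on bounded sets.

*Proof.* Fix $E$ and take the potential of Lemma 1, with $I=(-W/2,W/2)$. Add a small constant so that $E$ is not an eigenvalue of the half-ladders $l\ge1$ and $l\le0$. Long boxes made of whole periods then have spectrum uniformly away from $E$. Otherwise a slowly varying cutoff would produce approximate eigenvectors of a half-ladder.

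By fact 1, there are a length $r$ and a nonempty open set $O$ of potentials on $r$ rungs for which

$$\|G_{[1,r]}(1,r)\|^{1/2}\le1/(2C_0^2).$$

We may assume that this also holds at nearby energies.

Let $\Lambda=[a,b]$. For $l\le j<l'$ the resolvent identity gives

$$G_{[a,b]}(l,l')=G_{[a,j]}(l,j)\,J\,G_{[a,b]}(j+1,l')=G_{[a,b]}(l,j)\,J\,G_{[j+1,b]}(j+1,l').\tag{3}$$

Fill the space strictly between $l$ and $l'$ with disjoint cells $[j-1,j+r+1]$. Call a cell *closed* if the potential on $[j+1,j+r]$ lies in $O$. Condition on these inner rungs of all cells, and suppose that $s$ cells are closed.

Apply the first form of Eq. (3) after rungs $j-1$ and $j+r$ of each closed cell. This yields $2s+1$ factors. Each factor except the last depends only on potentials up to its own right end, so we can average from right to left.

The $s+1$ factors outside the closed cells have unconditioned end rungs, and each contributes at most $C_0$. For a closed cell, the second form of Eq. (3) gives

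$$G_{[a,j+r]}(j,j+r)=G_{[a,j+r]}(j,j)\,J\,G_{[j+1,j+r]}(j+1,j+r).$$

Averaging over rung $j$ contributes at most $1/(2C_0)$. The total is at most $C_02^{-s}$.

Cells are closed independently and with positive probability, so $\mathbb E\,2^{-s}$ decays exponentially in $|l-l'|$. Compactness gives uniformity in $E$. ∎

Next we use periodic potentials with exponentially thin spectra, a device familiar from limit-periodic operators [15].

**Lemma 3.** There are periodic potentials $A$ and $B$, with values in $(-W/2,W/2)$, whose spectra $S_A$ and $S_B$ are disjoint.

*Proof.* Draw the potentials on $p$ rungs uniformly from $[-W/4,W/4]$, and repeat them periodically to obtain $A$. Put $r=\lfloor(p-1)/2\rfloor$.

For $E\in S_A$, take a Bloch solution and a rung $l\in[1,p]$ where its norm is maximal. Express its value at $l$ through its values just outside $\Lambda=[l-r,l+r]$. Except at finitely many energies, this shows that one of $\|G_\Lambda(l,l\pm r)\|$ is at least $1/2$.

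The potentials in $\Lambda$ are independent. Lemma 2 and Markov's inequality therefore give $\mathbb E|S_A|\le Cpe^{-cp}$ for the Lebesgue measure of $S_A$.

Since $S_A$ is a union of at most $2p$ intervals, the difference set $S_A-S_A$ has measure at most $4p|S_A|$. For large $p$ and some sample this is less than $W/4$. Choose $s\in(0,W/4)$ outside the difference set, and put $B=A+s$. ∎

### C. Junction of two crystals

Let $\epsilon^*$ equal $A$ for $l\le-2$ and $B$ for $l\ge3$. On the eight sites with $-1\le l\le2$ it takes values $v_x\in(-W/2,W/2)$. Denote the corresponding operator and resolvent by $H_*$ and $G_*(z)$. The essential spectrum is $S=S_A\cup S_B$.

The next lemma excludes embedded eigenvalues and threshold resonances, by a rank-one argument in the spirit of Ref. [16].

**Lemma 4.** For almost every $v$, and every site $x$ on rungs $0$ and $1$, $G_*(x,x;z)$ is bounded for $z$ in the upper half-plane near $S$.

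*Proof.* On the eight sites, $G_*=[v+K_0-z-\Sigma(z)]^{-1}$. Here $K_0$ is the hopping, and the self-energy $\Sigma$ of the two half-ladders acts on rungs $-1$ and $2$ only.

The self-energy is a rational function of the decaying subspaces of the monodromy matrices, whose entries are polynomials in $z$. It is therefore algebraic in $z$. Removing its singular points and the band edges from $S$ leaves finitely many open intervals.

On none of these intervals does $\mathrm{Im}\,\Sigma(E+i0)$ vanish identically. Indeed, one half-ladder has spectrum there, and its end rung is cyclic because $J$ is invertible. Fix a test energy in each interval at which $\mathrm{Im}\,\Sigma\ge yy^\dagger$, with $y\ne0$ supported on one outer rung. At this energy,

$$\mathrm{Im}\,G_*(x,x)=[G_*(\mathrm{Im}\,\Sigma)G_*^\dagger](x,x)\ge|(G_*y)_x|^2.$$

The rational function $(G_*y)_x$ of $v$ is not identically zero. To see this, expand it in the variables $1/v_{x'}$ as a sum over walks. Take the path that starts at $x$, crosses the rung of $x$ if necessary, and runs along one leg to a site where $y\ne0$. It is the only walk from $x$ visiting exactly these sites once each, so its monomial has a nonzero coefficient.

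Now write $G_*(x,x;z)=1/[v_x-s_x(z)]$, where $s_x$ is algebraic and independent of $v_x$. For almost all values of the other seven potentials, $\mathrm{Im}\,s_x>0$ at every test energy. By analyticity, $s_x$ is then real at only countably many points of $S$. Almost every $v_x$ differs from all these real values.

An algebraic function extends continuously to the real axis as a map into the Riemann sphere. By compactness, $v_x-s_x(z)$ stays away from zero near $S$. ∎

Fix such a $v$. Choose $\kappa>0$ so that $\mathrm{dist}(S_A,S_B)\ge2\kappa$ and Lemma 4 holds within distance $2\kappa$ of $S$. Let $\Pi$ be the spectral projector of $H_*$ onto energies at distance at least $\kappa/2$ from $S$. It has finite rank.

Let $\theta$ be the indicator of $l\le0$. The matrices $\Pi u\Pi$, with $u$ a real, finitely supported potential, form a finite-dimensional and hence closed space. This space contains $\Pi\theta\Pi$, as a limit of truncations. Subtracting a suitable $u$ from $\theta$, we obtain a fixed bounded real function $f$ and a number $l_1$ with

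$$f=1\ \text{ for } l<-l_1,\qquad f=0\ \text{ for } l>l_1,\qquad \Pi f\Pi=0.\tag{4}$$

**Lemma 5.** Let $\ell$ be large, and let $\Lambda=[-L,L]$ with $L>\ell$. Suppose that $|\epsilon_x-\epsilon_x^*|\le2/\ell$ for $|l|\le\ell$, and that the levels of $H_\Lambda$ are at least $\ell^{-14}$ apart. Then for every normalized mode, $\langle\Phi,f\Phi\rangle$ is within $C_1/\ell$ of $0$ or of $1$. The constant $C_1$ depends only on $W$ and $q$.

*Proof.* Let $E$ be the energy of $\Phi$, and put $w=\|\Phi_0\|+\|\Phi_1\|$. The transfer matrix gives $\|\Phi_l\|\le Cw$ for $|l|\le l_1+3$.

Suppose first that $\mathrm{dist}(E,S_B)\ge\kappa$. Apply fact 1 to the periodic $B$ operator, with its potential replaced by $\epsilon$ on $[3,\ell]$. This gives

$$\|\Phi_l\|\le C\big(we^{-cl}+e^{-c(\ell-l)}\big),\qquad 3\le l\le\ell.\tag{5}$$

The restriction $\Phi_<$ of $\Phi$ to $l\le\ell/2$ therefore solves the eigenvalue equation up to an error $Ce^{-c\ell}$. By the level spacing, its component orthogonal to $\Phi$ is exponentially small. That component has squared norm $t(1-t)$, where $t=\|\Phi_<\|^2$. Hence $\Phi$ lives on one side of $\ell/2$, up to exponentially small weight. If $\mathrm{dist}(E,S_A)\ge\kappa$, the mirror statements hold at $-\ell/2$.

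There are now three cases.

*Case 1: $\mathrm{dist}(E,S_A)<\kappa$.* Put $u_l=\max(0,1-|l|/\ell)\Phi_l$ and $z=E+i/\ell$. Then $\|(H_*-z)u\|\le C/\ell$. For $x$ on rungs $0$ and $1$, Lemma 4 gives

$$|u_x|\le\|G_*(\bar z)\delta_x\|\,\frac C\ell=\big[\ell\,\mathrm{Im}\,G_*(x,x;z)\big]^{1/2}\frac C\ell\le\frac C{\sqrt\ell}.$$

Thus $w^2\le C/\ell$. If $\Phi$ lives to the right of $\ell/2$, then $\langle\Phi,f\Phi\rangle$ is exponentially small. If it lives to the left, Eqs. (4) and (5) give $|\langle\Phi,(1-f)\Phi\rangle|\le C/\ell$.

*Case 2: $\mathrm{dist}(E,S_B)<\kappa$.* This is the mirror image of case 1.

*Case 3: $\mathrm{dist}(E,S)\ge\kappa$.* The mode lives in one of the three pieces separated by $\pm\ell/2$. The outer pieces give the values $1$ and $0$. For the central piece $u$ we have $\|(H_*-E)u\|\le C/\ell$, and so $\|(1-\Pi)u\|\le C/\ell$. Since $\Pi f\Pi=0$, it follows that $|\langle u,fu\rangle|\le C/\ell$. ∎

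### D. Barriers

For a large integer $N$, put $L=N^5$. The box $\Lambda=[-L,L]$ has $m=4L+2$ sites. We call it an *$N$-barrier* if its modes can be given centers $l_\mu\in\Lambda$ and charges $\sigma_\mu\in\{0,1\}$ with the following properties.

- **(B1)** $\|\Phi_{\mu,l}\|\le e^{-N^{5/2}}$ whenever $|l-l_\mu|>N^3$.
- **(B2)** $\sigma_\mu=1$ if $l_\mu<-2N^3$, and $\sigma_\mu=0$ if $l_\mu>2N^3$.
- **(B3)** $|\sum_\mu k_\mu E_\mu|\ge\delta\equiv N^{-12N}$ for all integer vectors $k$ with $\sum_\mu|k_\mu|\le2N+2$ and $\sum_\mu k_\mu\sigma_\mu\ne0$.

Translated boxes are treated in the same way.

**Proposition 1.** There is a constant $a=a(W,q)$ such that, for large $N$, a box is an $N$-barrier with probability at least $N^{-aN}$.

*Proof.* Put $\ell=C_2N$, with a fixed integer $C_2\ge8C_1$. The event that $|\epsilon_x-\epsilon_x^*|\le1/\ell$ for all $|l|\le\ell$ has probability

$$(2/W\ell)^{4\ell+2}\ge4N^{-5C_2N}.$$

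Let $\mathbb P_0$ be the law conditioned on this event. Under $\mathbb P_0$ the potentials are independent and uniform, with densities at most $C\ell$.

Cover the spectrum by overlapping intervals of length $2N^{-13}$. By fact 4, all level spacings exceed $N^{-13}$, except with $\mathbb P_0$-probability $Cm^2\ell^2N^{-13}=O(1/N)$.

Take a sample with such spacings, and consider the potentials $\epsilon+\eta f$ with $0\le\eta\le\eta_0=N^{-14}$. Lemma 5 applies to all of them. Consequently

$$\frac{dE_\mu}{d\eta}=\langle\Phi_\mu,f\Phi_\mu\rangle,\qquad \Big|\frac{dE_\mu}{d\eta}-\sigma_\mu\Big|\le\frac1{4N+4},\tag{6}$$

where $\sigma_\mu\in\{0,1\}$ is independent of $\eta$ by continuity.

For each $k$ in (B3), the derivative of $\sum_\mu k_\mu E_\mu$ thus has a fixed sign and modulus at least $1/2$. The inequality in (B3) fails on a set of $\eta$ of length at most $4\delta$. There are at most $(2m+1)^{2N+2}\le N^{11N}$ such vectors, so the excluded fraction of $[0,\eta_0]$ tends to zero.

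The shift by $\eta f$ changes $\mathbb P_0$ by at most $Cm\ell\eta_0=o(1)$ in total variation. Averaging over $\eta$, we conclude that the unshifted potential satisfies Eq. (6) and (B3) with $\mathbb P_0$-probability at least $1/2$.

Finally, let $l_\mu$ be a rung of maximal weight, so that $\|\Phi_{\mu,l_\mu}\|\ge m^{-1/2}$. By Lemma 2, fact 3 and Markov's inequality, (B1) fails with unconditional probability at most $e^{-cN^3}$. This is much less than $N^{-5C_2N}$. Property (B2) follows from (B1) and Eqs. (4) and (6). We may take $a=5C_2$. ∎

Define a density and a length by

$$\rho=N^{-33N},\qquad D=\lceil N^{(a+34)N}\rceil .$$

Divide the ladder into disjoint boxes, which are barriers independently. A window of $D$ rungs contains on average at least $2N/\rho$ barriers. By the Chernoff bound, it contains fewer than $N/\rho$ with probability at most $e^{-1/\rho}$. The Borel-Cantelli lemma then gives the following property.

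**(A)** Almost surely, for all large $N$, every window of $D$ consecutive rungs within $|l|\le e^{N^3}$ contains at least $N/\rho$ disjoint $N$-barriers.

## IV. Nonlinear wave packet spreading

Put

$$R(\tau)=\exp\big(K\sqrt{\ln\tau\,\ln\ln\tau}\,\big).$$

Call a rung *hot* if $|\beta|n_l(s)\ge1/R(\tau)$ at some time $0\le s\le\tau$. Let $X(\tau)$ be the larger of $l_0$ and the greatest $|l|$ among hot rungs.

**Theorem.** For every $W>0$ and every flux $q$ there is a constant $K$ with the following property. For almost every disorder realization, every $\beta$, every normalized initial state supported in $|l|\le l_0$, and all $\tau\geq\tau_0$,

$$n_{\max}(\tau)\ge1/R(\tau),\qquad P(\tau)\le R(\tau)^2,\tag{7}$$

$$\sqrt{m_2(\tau)}\le X(\tau)+R(\tau).\tag{8}$$

The time $\tau_0$ depends on the realization and on $l_0$. For Eq. (7) it also depends on $\beta$.

Three consequences are immediate.

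1. If the packet spreads homogeneously, in the weak sense that $n_{\max}=O(m_2^{-\gamma})$ for some $\gamma>0$, then $m_2=O(R^{1/\gamma})$. The picture of Ref. [2] has $\gamma=1/2$, so its law $m_2\simeq g(q)\tau^{1/3}$ cannot be asymptotic at any flux.
2. If the density obeys any envelope $\sup_\tau n_l(\tau)=O(|l|^{-\gamma})$, then $m_2=O(R^{2}+R^{2/\gamma})$. This also covers packets with a self-trapped core.
3. For small $|\beta|$ no rung is hot while $|\beta|R(\tau)<1$. Hence $m_2\le(l_0+R)^2$ holds unconditionally for $\tau_0\le\tau\le\exp(c\ln^2|\beta|/\ln|\ln|\beta||)$. This is the time scale of Refs. [5,6], now at fixed hopping, although we do not obtain the bounded $m_2$ of Ref. [6].

### A. Leakage through a barrier

Let $n_\Lambda$ be the norm in a barrier. Let $n_<$ be the norm on all rungs up to and including its center.

**Proposition 2.** Let $N$ be large, independently of $\beta$. Suppose that $|\beta|n_l\le\rho$ on an $N$-barrier throughout $[\tau_1,\tau_2]$. Then

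$$|n_<(\tau_2)-n_<(\tau_1)|\le2n_\Lambda(\tau_1)+2n_\Lambda(\tau_2)+(\tau_2-\tau_1)N^{-N^2}.\tag{9}$$

*Proof.* Center the barrier at $0$, and expand $\psi=\sum_\mu c_\mu\Phi_\mu$ inside it. Then $|c_\mu|^2\le n_\Lambda\le1$ and $|\beta|n_\Lambda\le m\rho$. We call a quantity *negligible* if it is at most a fixed power of $N$ times $e^{-N^{5/2}}$.

*Mode equations.* Write $\frac12\sum_{x\in\Lambda}|\psi_x|^4$ in the variables $c_\mu$. Delete all monomials containing two modes whose centers are more than $2N^3$ apart, and call the result $h_1$. By (B1), the deleted overlap integrals are negligible. With $h_0=\sum_\mu E_\mu|c_\mu|^2$ and $h=h_0+\beta h_1$,

$$i\dot c_\mu=\frac{\partial h}{\partial\bar c_\mu}+b_\mu^-+b_\mu^++r_\mu.\tag{10}$$

Here $r_\mu$ is negligible, and the boundary terms are

$$b_\mu^-=-\Phi_{\mu,-L}^\dagger J^{-1}\Psi_{-L-1},\qquad b_\mu^+=-\Phi_{\mu,L}^\dagger J\Psi_{L+1}.$$

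*Normal form.* We use the bracket

$$\{F,F'\}=-i\sum_\mu\big(\partial_{c_\mu}F\,\partial_{\bar c_\mu}F'-\partial_{\bar c_\mu}F\,\partial_{c_\mu}F'\big).$$

A monomial has *order* $j$ if it contains $j+1$ factors $c$ and $j+1$ factors $\bar c$. Orders add under the bracket. Let $\|F\|$ be the sum of the moduli of the coefficients of $F$. For orders up to $N$,

$$\|\{F,F'\}\|\le d\,\|F\|\|F'\|,\qquad d=2(N+1)^2.$$

For a given monomial, let $k_\mu$ be the power of $c_\mu$ minus the power of $\bar c_\mu$. Call the monomial *charged* if $\sum_\mu k_\mu\sigma_\mu\ne0$. Uncharged monomials commute with $Q_0=\sum_\mu\sigma_\mu|c_\mu|^2$.

We seek a real polynomial $\chi=\sum_{j=1}^N\beta^j\chi_j$, with $\chi_j$ of order $j$, such that the formal series $e^Yh$ has no charged terms up to order $N$. Here $Y=\{\cdot,\chi\}$.

The coefficient of $\beta^j$ in $e^Yh$ is $\{h_0,\chi_j\}+Z_j$. The polynomial $Z_j$ is a sum of at most $2^j$ nested brackets of two kinds:

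- $h_0$ with at least two $\chi_i$, whose orders add up to $j$;
- $h_1$ with any number of $\chi_i$, whose orders add up to $j-1$.

Define $\chi_j$ by multiplying each charged monomial of $Z_j$ by $i/\sum_\mu k_\mu E_\mu$. This preserves reality and cancels the charged terms. By (B3), $\|\chi_j\|\le\|Z_j\|/\delta$.

Put $\Gamma=N^{15N}$. If $\|\chi_i\|\le\Gamma^{2i-1}$ for all $i<j$, then

$$\|\chi_j\|\le\delta^{-1}(2d)^N(\|h_0\|+\|h_1\|)\,\Gamma^{2j-2}\le\Gamma^{2j-1}.$$

The last step uses $(2d)^N=N^{2N+o(N)}$ and the fact that $\|h_0\|+\|h_1\|$ is polynomial in $N$. The bound thus holds for all $j\le N$.

Let $Q=\sum_{j=0}^N\beta^jQ_j$ be the truncation of $e^{-Y}Q_0$. The same counting gives, for $j\ge1$,

$$\|Q_j\|\le(2d)^Nm\,\Gamma^{2j-1}\le\Gamma^{2j}.$$

The series $\{e^{-Y}Q_0,h\}=e^{-Y}\{Q_0,e^Yh\}$ vanishes up to order $N$. Therefore $\{Q,h\}=\beta^{N+1}\{Q_N,h_1\}$. Since $\Gamma^2m\rho\le N^{-2N}$, along the solution we have

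$$|Q-Q_0|\le n_\Lambda,\qquad|\partial_{c_\mu}Q|\le2,\qquad|\{Q,h\}|\le d\,\|h_1\|N^{-2N^2}.\tag{11}$$

*Locality.* A charged monomial of $h_1$ contains modes of both charges. By (B2), all its centers satisfy $|l_\mu|\le4N^3$. A bracket with $h_1$ enlarges this range by at most $2N^3$, while brackets with $h_0$ or $Q_0$ do not enlarge it.

By induction, $\chi_j$ and $Q_j$ with $j\ge1$ involve only modes with $|l_\mu|\le(2j+2)N^3<L-N^3$. For these modes, $b_\mu^\pm$ are negligible.

The boundary terms therefore act only through $Q_0$, to whose time derivative they contribute $2\,\mathrm{Im}\sum_\mu\sigma_\mu\bar c_\mu(b_\mu^-+b_\mu^+)$. By (B1) and (B2), this equals $2\,\mathrm{Im}\sum_\mu\bar c_\mu b_\mu^-$ up to a negligible error. The latter is exactly the current entering $\Lambda$ from the left.

Equations (10) and (11) now show that $F=Q+\sum_{l<-L}n_l$ obeys $|\dot F|\le N^{-N^2}$. Both $Q_0$ and $\sum_{l=-L}^0n_l$ lie in $[0,n_\Lambda]$, so $|F-n_<|\le2n_\Lambda$. Integration gives Eq. (9). ∎

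### B. Proof of the theorem

Fix a realization with property (A). Given a large $\tau$, let $N$ be the least integer with $N^{N^2}\ge\tau^{10}$. Then

$$N\ln N=(1+o(1))\sqrt{5\ln\tau\,\ln\ln\tau},\qquad \tau N^{-N^2}\le\tau^{-9},\qquad e^{N^3}\geq\tau^{10}.$$

With $K=3(a+67)$ we have $D/\rho=o(R(\tau))$. In particular, $D$ and $1/\rho$ are both $\tau^{o(1)}$.

*The peak.* Put $\rho'=\rho/(1+|\beta|)$. If $n_{\max}(\tau)\ge\rho'$, we are done. Otherwise, since $n_{\max}(0)>\rho'$, there is a last time $\tau_1<\tau$ at which $n_{\max}=\rho'$. Let this maximum be attained at rung $l_*$. Equation (2) gives $|l_*|\le\tau^2$.

Each of the two windows of $D$ rungs adjacent to $l_*$ contains at least $N/\rho>64/\rho'$ disjoint barriers. At any given time, fewer than $32/\rho'$ of them can hold a norm greater than $\rho'/32$. We can therefore choose one barrier on each side with $n_\Lambda\le\rho'/32$ at both $\tau_1$ and $\tau$.

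Proposition 2 applies on $[\tau_1,\tau]$. The norm between the two centers changes by at most $\rho'/4+2\tau^{-9}\le\rho'/2$. At time $\tau$, a norm of at least $\rho'/2$ thus remains on at most $2D+1$ rungs, and

$$n_{\max}(\tau)\ge\frac{\rho'}{6D}\ge\frac1{R(\tau)}.$$

Since $P\le n_{\max}^{-2}$, this proves Eq. (7).

*The second moment.* If $X\ge\tau^2$, Eq. (8) follows from Eq. (2). Otherwise consider the window $(X,X+D]$. It contains disjoint barriers $\Lambda_1,\Lambda_2,\dots$, numbered from left to right, and there are at least $N/\rho$ of them. On all of them $|\beta|n_l<1/R\le\rho$ throughout $[0,\tau]$. They are initially empty, as is everything to their right.

Let $T_i$ be the norm to the right of $\Lambda_i$ at time $\tau$, and put $T_0=1$. Proposition 2 and norm conservation give

$$T_i\le2n_{\Lambda_i}(\tau)+\tau^{-9}\le2(T_{i-1}-T_i)+\tau^{-9}.$$

Hence $T_i\le(2/3)^i+\tau^{-9}$. Since $N/\rho\gg\ln\tau$, the norm beyond $X+D$ is at most $2\tau^{-9}$. The same holds on the left.

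By the Cauchy-Schwarz inequality and Eq. (2), these tails contribute $O(\tau^{-5/2})$ to $m_2$. Therefore $m_2\le(X+D)^2+1\le(X+R)^2$, which is Eq. (8). ∎

## V. Summary

We have proved that a wave packet in the disordered flux ladder dilutes no faster than $\exp(-K\sqrt{\ln\tau\ln\ln\tau})$, for every flux, disorder strength and nonlinearity. Homogeneous subdiffusion with exponent $1/3$, or with any positive exponent, must therefore be a transient. The rate comes from a simple balance: order $N$ of the normal form costs a factor $N^{O(N)}$ in density and in barrier spacing, and it confines the norm for a time $N^{N^2}$. With rungs replaced by single sites, the same proof applies to the ordinary nonlinear Anderson chain.

The result has two limits. First, it does not bound $m_2$ unconditionally for all times. Equation (8) shows that power-law growth would require hot spots of density $\tau^{-o(1)}$ at power-law distances, and we have not excluded these. Second, we have not estimated $K$ or $\tau_0$. The theorem therefore does not conflict with the flux-dependent prefactor measured over finite times in Ref. [2].

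It remains open whether the exponent $1/2$ can be lowered to the value $1/3$ predicted in Ref. [3].
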